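\documentclass{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbf E}
\newcommand{\prob}{\mathbf P}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\rad}{rad}
\DeclareMathOperator{\diam}{diam}

\begin{document}

\title[Nonpositive curvature and random $2$-complexes]{Nonpositive curvature and the fundamental group of random $2$-complexes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The fundamental group of the Linial--Meshulam complex $Y(n,n^{-\alpha})$ is hyperbolic when $\alpha>1/2$. We ask whether this coarse negative curvature comes from a CAT(0) metric. For $\alpha>3/4$ we show that it does, in a dimension depending only on $\alpha$. Our main result goes the other way. For every $d$, if $\alpha$ is close enough to $1/2$, then with high probability every isometric action of the group on every complete CAT(0) space of dimension at most $d$ has a fixed point.

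The same holds for triangular random groups at densities near $1/2$. This gives torsion-free hyperbolic groups of geometric dimension two with the fixed point property in any prescribed dimension. The main step is a deterministic Poincar\'e inequality for maps from graphs to finite dimensional CAT(0) spaces. It rests on counts of small subgraphs, and cannot be obtained from eigenvalues.
\end{abstract}

\maketitle

\section{Introduction}

In this article we show that shortly before a random $2$-complex becomes simply connected, its fundamental group is infinite and hyperbolic, and yet fixes a point whenever it acts on a complete CAT(0) space of a given dimension. One reason to look at this is to understand the geometry of these groups as they approach collapse. Another is Gromov's question whether hyperbolic groups act geometrically on CAT(0) spaces \cite{Gr93}, for which random groups are natural test cases.

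The model is due to Linial and Meshulam \cite{LM}.

\begin{definition}
The {\it random $2$-complex} $Y(n,p)$ has vertex set $[n]$, all $\binom n2$ edges, and each of the $\binom n3$ triangles independently with probability $p$. A property holds {\bf asymptotically almost surely (a.a.s.)} if its probability tends to $1$ as $n\to\infty$.
\end{definition}

\begin{theorem}[Babson, Hoffman and Kahle \cite{BHK}]\label{bhk}
If $p\ge n^{-\alpha}$ with $\alpha<\frac12$, then $Y(n,p)$ is a.a.s.\ simply connected. If $p=O(n^{-\alpha})$ with $\alpha>\frac12$, then a.a.s.\ $\pi_1(Y(n,p))$ is nontrivial and hyperbolic, and $Y(n,p)$ satisfies a linear isoperimetric inequality whose constant depends only on $\alpha$.
\end{theorem}

Luria and Peled \cite{LP} sharpened the first statement to $p\ge Cn^{-1/2}$ for any $C>\sqrt{27/256}$. Costa and Farber \cite{CF} showed that the group has cohomological dimension at most two for $p\ll n^{-3/5}$, and that $2$-torsion appears beyond that point. Hoffman, Kahle and Paquette \cite{HKP} found the threshold for property (T) to be $p=2\log n/n$.

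The hyperbolicity in Theorem \ref{bhk} comes from an isoperimetric inequality, and no metric of nonpositive curvature is produced. Our first result supplies one in part of the range, including values of $p$ for which the group has property (T).

\begin{theorem}\label{sparse}
Let $\frac34<\alpha<1$ and $p=O(n^{-\alpha})$. Then a.a.s.\ $\pi_1(Y(n,p))$ acts properly and cocompactly on a CAT(0) simplicial complex of dimension less than $9/(4\alpha-3)$.
\end{theorem}

Our main result is that no bound on the dimension survives as $\alpha$ decreases to $\frac12$, even if we ask only for an action without a fixed point.

\begin{definition}
A CAT(0) space has {\bf dimension at most $d$} if all of its compact subsets have covering dimension at most $d$. A group has {\bf property $F_d$} if each of its isometric actions on a complete CAT(0) space of dimension at most $d$ has a global fixed point.
\end{definition}

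This is Kleiner's geometric dimension \cite{Kl}, and for polyhedral complexes it is the usual one. The space need not be locally compact and the action need not be semisimple.

\begin{theorem}\label{main}
There is an absolute constant $c>0$ such that for every $d\ge1$, if
$$p\ \ge\ n^{-\frac12-cd^{-14}},$$
then $\pi_1(Y(n,p))$ a.a.s.\ has property $F_d$.
\end{theorem}

\begin{corollary}\label{cor}
If $\frac12<\alpha\le\frac12+cd^{-14}$, then $\pi_1(Y(n,n^{-\alpha}))$ is a.a.s.\ an infinite hyperbolic group with no proper isometric action on a complete CAT(0) space of dimension at most $d$.
\end{corollary}

By Theorems \ref{sparse} and \ref{main}, for each $d\ge10$ property $F_d$ sets in between $n^{-3/4-9/(4d)}$ and $n^{-1/2-cd^{-14}}$. A power of $n$ therefore separates its threshold from both the threshold for property (T) and the threshold for simple connectivity.

Fixed point theorems for CAT(0) spaces in the style of Garland \cite{Ga} were developed by Wang \cite{Wa}, Gromov \cite{Gr03} and Izeki and Nayatani \cite{IN}. For their use on random groups see also \cite{IKN,NS}, and for Banach targets see \cite{Op}. These applications begin with a spectral gap, and need a hypothesis on the target which lets the gap carry over from Hilbert space. A bound on the dimension is not such a hypothesis. Lattices acting on $\tilde A_2$-buildings have links with arbitrarily good spectral gap, and they act properly in dimension two; see also Kondo's cones over expanders \cite{Ko}. In Theorem \ref{main} nothing is assumed about the CAT(0) space beyond completeness and dimension, so it may be built from the random complex itself, as in Theorem \ref{sparse}.

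The proof applies equally to \.Zuk's model of random groups \cite{Zu}.

\begin{definition}
The {\it triangular random group} on $n$ generators at density $D$ is given by $\lfloor(2n-1)^{3D}\rfloor$ relators, chosen independently and uniformly among the cyclically reduced words of length three.
\end{definition}

For $D<\frac12$ this group is a.a.s.\ infinite, hyperbolic and torsion-free, with an aspherical presentation \cite{Zu,Ol}.

\begin{theorem}\label{triangular}
For every $d\ge1$ and $D>\frac12-\frac c3d^{-14}$, the triangular random group at density $D$ a.a.s.\ has property $F_d$. In particular, there are infinite torsion-free hyperbolic groups of geometric dimension two with property $F_d$.
\end{theorem}

Two-dimensional groups which need three dimensions to act geometrically on a CAT(0) space were constructed by Bridson \cite{Br} and by Brady and Crisp \cite{BC}. Hyperbolic groups with fixed point properties in any given dimension were constructed in \cite{ABJLMS}, where the fixed points are forced by finite subgroups. Theorem \ref{triangular} shows that an arbitrarily large gap in dimension occurs without torsion, and for generic presentations.

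Theorems \ref{main} and \ref{triangular} follow from a statement with no randomness in it. Roughly, a graph is $(\alpha,N,\eta)$-generic if its subgraphs on at most $N$ vertices are spread as evenly as in the random graph $G(n,n^{-\alpha})$, up to a factor $1+\eta$. The precise meaning is given in Definition \ref{generic}.

\begin{theorem}\label{poincare}
Let $d\ge1$ and $\alpha=\frac12+cd^{-14}$. There are $N$ and $\eta>0$ with the following property. If $G$ is an $(\alpha,N,\eta)$-generic graph and $f$ maps its vertices to a complete CAT(0) space $(X,\rho)$ of dimension at most $d$, then for some $o\in X$
$$(1+\eta)\,\E_v\,\rho(o,f(v))^2\ \le\ \E_{vw}\,\rho(f(v),f(w))^2,$$
where $v$ is a uniform vertex on the left and $vw$ is a uniform edge on the right.
\end{theorem}

We have not tried to optimize the exponent $14$. We do not decide whether, for a fixed $\alpha\in(\frac12,\frac34]$, the group $\pi_1(Y(n,n^{-\alpha}))$ acts geometrically on a CAT(0) space of some large dimension.

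Theorem \ref{sparse} is proved in Section \ref{s:sparse}. Section \ref{s:outline} explains the plan for Theorem \ref{main} and reduces the remaining results to Theorem \ref{poincare}. Section \ref{s:mixing} proves a mixing lemma for CAT(0) cones, and Section \ref{s:poincare} uses it to prove Theorem \ref{poincare}. Two standard ingredients, a subgraph count and a fixed point criterion, are proved in the appendices.

\section{Proof of Theorem \ref{sparse}}\label{s:sparse}

Write $Y=Y(n,p)$ and $\Gamma=\pi_1(Y)$, and let $\widetilde Y$ be the universal cover. For a complex $W$, let $f_0(W)$ and $f_2(W)$ be its numbers of vertices and triangles. With equilateral triangles, $\widetilde Y$ fails to be CAT(0) only where a link has a cycle of length at most five. We will gather these defects into bounded clusters and replace each cluster by a solid simplex.

We first lift the sparsity of $Y$ to $\widetilde Y$, sorting triangles by multiplicity as in \cite{BHK}.

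\begin{lemma}\label{lift}
Fix $\alpha>0$ and $M$, and let $p=O(n^{-\alpha})$. Then a.a.s.\ every union $W$ of at most $M$ triangles of $\widetilde Y$ has $f_0(W)\ge\alpha f_2(W)$.
\end{lemma}

\begin{proof}
A fixed complex with $f_0<\alpha f_2$ has $O(n^{f_0-\alpha f_2})=o(1)$ copies in $Y$ in expectation. So a.a.s.\ the inequality holds for all unions of at most $M$ triangles of $Y$. Given $W\subset\widetilde Y$, let $W_i\subset Y$ be the union of the triangles having at least $i$ lifts in $W$. Different lifts of a triangle are disjoint, so each vertex of $W_i$ has at least $i$ lifts in $W$. Hence
$$f_0(W)\ge\sum_{i\ge1}f_0(W_i)\ge\alpha\sum_{i\ge1}f_2(W_i)=\alpha f_2(W).\qedhere$$
\end{proof}

Consider a partition of the triangles of $\widetilde Y$, and regard each part as a subcomplex. A {\bf short cycle} consists of distinct vertices $u,v_1,\dots,v_j$ and distinct parts $B_1,\dots,B_j$, where $2\le j\le5$, such that $u,v_i,v_{i+1}\in B_i$ for all $i$ modulo $j$. The partition is {\bf stable} if it has no short cycle.

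We will use the following observation twice. Suppose that we have such a configuration, except that the $B_i$ are only known not to be all equal. Then there is still a short cycle. Indeed, at a repeated part the cyclic sequence splits into two shorter ones, and at least one of these is not constant.

\begin{lemma}\label{partition}
Under the hypotheses of Theorem \ref{sparse}, a.a.s.\ there is a $\Gamma$-invariant stable partition whose parts are connected and have fewer than $M=9/(4\alpha-3)$ vertices.
\end{lemma}

\begin{proof}
Assume the conclusion of Lemma \ref{lift} for unions of at most $5M$ triangles. Start from the partition into single triangles. Repeatedly merge the parts of a short cycle, in any order which eventually attends to every short cycle. The parts remain connected. We claim that each part $B$ always satisfies
\begin{equation}\label{cluster}
f_0(B)\le\tfrac34f_2(B)+\tfrac94\qquad\text{and}\qquad f_2(B)\le M .
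\end{equation}
This holds for a triangle. Suppose that $B_1,\dots,B_j$ are merged into $B$. In $\sum_if_0(B_i)$ the vertex $u$ is counted $j$ times, and each $v_i$ at least twice. So
$$f_0(B)-\tfrac34f_2(B)\le\tfrac94j-(2j-1)=\tfrac j4+1\le\tfrac94 .$$
Since $f_2(B)\le5M$, we also have $\alpha f_2(B)\le f_0(B)$, and therefore $f_2(B)\le M$. This proves (\ref{cluster}), which gives $f_0(B)\le\frac34M+\frac94=\alpha M<M$.

The part containing a given triangle changes only finitely often, so the process has a limit, and the limit is stable. By the observation above, any stable partition coarser than the current one puts all parts of a short cycle together. So the limit refines every stable partition. This determines it uniquely, and hence it is $\Gamma$-invariant.
\end{proof}

\begin{proof}[Proof of Theorem \ref{sparse}]
Form a simplicial complex $Z$ by adding to $\widetilde Y$ the full simplex on the vertex set of each part in Lemma \ref{partition}. Make each simplex regular Euclidean with unit sides. Then $\dim Z<M$, and $\Gamma$ acts properly and cocompactly on $Z$. As the parts are connected, each new edge is homotopic within its simplex to a path in $\widetilde Y$. So $Z$ is simply connected. By \cite[Theorem II.5.4]{BH} it suffices to show that the link of each vertex $u$ is locally CAT(1) and contains no isometrically embedded circle of length less than $2\pi$.

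Apart from isolated points, the link is a union of regular spherical simplices of side $\pi/3$, one for each part containing $u$. Two of them share at most one vertex, by stability with $j=2$. So the link is locally CAT(1).

An isometrically embedded circle cannot lie in one of these simplices. Cut it at the vertices where it passes from one simplex to another. Each resulting arc has length at least $\pi/3$. If the circle were shorter than $2\pi$ there would be at most five arcs, and the observation would give a short cycle.
\end{proof}

\section{Outline of Theorem \ref{main}}\label{s:outline}

\subsection{Notation}

An {\bf embedding} of a graph $H$ in a graph $G$ is an injective map on vertices which takes edges to edges. We identify a set $S$ of vertices of $H$ with the subgraph it induces, and write $e(S)$ for its number of edges. For a fixed $\alpha\in(0,1)$ put
$$\delta(S)=|S|-\alpha\,e(S).$$
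This function is submodular: $\delta(S\cup S')+\delta(S\cap S')\le\delta(S)+\delta(S')$. The next notion comes from the work of Shelah and Spencer \cite{SS,Sp}.

\begin{definition}
A set $A\subseteq H$ is {\bf safe} in $H$ if $\delta(S)>\delta(A)$ whenever $A\subsetneq S\subseteq H$.
\end{definition}

\begin{definition}\label{generic}
A finite graph $G$ with at least $N^2$ vertices is {\bf $(\alpha,N,\eta)$-generic} if the following holds. For every graph $H$ with at most $N$ vertices and every safe $A\subseteq H$, there is $\mu>0$ such that each embedding of $A$ in $G$ has between $\mu$ and $(1+\eta)\mu$ extensions to an embedding of $H$.
\end{definition}

We allow $A=\emptyset$, in which case the condition says that $H$ embeds. The definition is used in one way: if $\phi$ is a uniformly random embedding of $H$ and $A$ is safe, then the law of $\phi|_A$ has density between $1-\eta$ and $1+\eta$ with respect to the uniform law on embeddings of $A$.

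\subsection{Sketch of proof of Theorem \ref{main}}

Each link of $Y(n,p)$ is distributed as $G(n-1,p)$. The following version of Spencer's theorem \cite{Sp} is proved in Appendix 1.

\begin{lemma}\label{count}
Fix $\alpha\in(0,1)$, $N$ and $\eta>0$. If $p=n^{-\alpha+o(1)}$, then $G(n,p)$ is $(\alpha,N,\eta)$-generic with probability $1-o(1/n)$.
\end{lemma}

To pass from links to the group we use a known criterion \cite{Wa,Gr03,IN}, proved in Appendix 2. The complex need not be simplicial, and its links may be multigraphs.

\begin{lemma}\label{garland}
Let $K$ be a finite connected $2$-complex whose $2$-cells are triangles, with each edge in some triangle. Let $(X,\rho)$ be a complete CAT(0) space and let $\theta<1$. Suppose that for every vertex link of $K$, and every map $f$ from the vertices of that link to $X$, there is $o\in X$ with
\begin{equation}\label{local}
\E\,\rho(o,f(v))^2\le\theta\,\E\,\rho(f(v),f(w))^2,
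\end{equation}
where $(v,w)$ is a uniform oriented edge of the link. Then every isometric action of $\pi_1(K)$ on $X$ has a fixed point.
\end{lemma}

So everything depends on the constant in Theorem \ref{poincare} being larger than $1$. Here is why it is. Put $\alpha=\frac12+\epsilon$. About an $n^{-4\epsilon}$ fraction of all pairs of vertices are diagonals of $4$-cycles. For small $\epsilon$ this is so many that, under any map to a CAT(0) space, their mean square length is at least about twice the variance of the map. In a CAT(0) quadrilateral, the squares of the two diagonals sum to at most the squares of the four sides. Together these facts give a constant just below $1$, in any dimension.

To get past $1$ we examine the case of near equality. Then the two diagonals of a typical $4$-cycle have almost the same midpoint. A copy of $K_{2,3}$ therefore gives three points any two of which have almost the same midpoint. From this we deduce that the diagonals have nearly constant length. We then find many points forming an almost regular simplex with the circumradius it would have in Hilbert space, which is impossible in dimension $d$.

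We now deduce the results of the introduction from Theorem \ref{poincare}.

\begin{proof}[Proof of Theorem \ref{main}]
Adding triangles replaces $\pi_1$ by a quotient, and $F_d$ passes to quotients. So we may assume that $p=n^{-\alpha}$ with $\alpha=\frac12+cd^{-14}$. Take $N$ and $\eta$ from Theorem \ref{poincare}. By Lemma \ref{count} and the Chernoff bound, a.a.s.\ all $n$ links are $(\alpha,N,\eta)$-generic and have all degrees $(1+o(1))np$. Theorem \ref{poincare} then gives (\ref{local}), simultaneously for all $X$ of dimension at most $d$, with $\theta=(1+o(1))/(1+\eta)<1$. Apply Lemma \ref{garland}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
It remains to check that $\Gamma=\pi_1(Y)$ is a.a.s.\ infinite, and we do this for all $\frac12<\alpha<1$. By Theorem \ref{bhk} and \cite[Theorem III.H.2.9]{BH}, the $1$-skeleton of $\widetilde Y$ is hyperbolic with a constant depending only on $\alpha$. Suppose that $\Gamma$ is finite. Then some vertex orbit has diameter bounded in terms of $\alpha$ \cite[Lemma III.$\Gamma$.3.3]{BH}. The action is free and all degrees are $n-1$, so $|\Gamma|\le n^C$ with $C=C(\alpha)$. Meshulam \cite{Me} proved that for fixed $C$ and $p\gg\log n/n$, a.a.s.\ $\Gamma$ has no nontrivial quotient of order at most $n^C$. So $\Gamma$ is trivial, contrary to Theorem \ref{bhk}.
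\end{proof}

\begin{proof}[Proof of Theorem \ref{triangular}]
Let $\alpha=\frac12+cd^{-14}$, so that $2-\alpha<3D$. Since $F_d$ passes to quotients, it suffices to treat a Poisson number of independent relators, with mean $n^{2-\alpha}$. The presentation complex has a single link, whose vertices are the $2n$ generators and inverses. It is the union of three multigraphs $L_1,L_2,L_3$, to which a relator $xyz$ contributes the edges $\{x^{-1},y\}$, $\{y^{-1},z\}$ and $\{z^{-1},x\}$ respectively.

Each reduced word $xy$ has $2n-2$ or $2n-1$ cyclically reduced completions $xyz$. So within each $L_i$ the edge multiplicities are independent Poisson variables, all of mean $(1+o(1))q$ with $q=\frac12n^{-\alpha}$. Thus $L_i$ contains a copy of $G(2n,(1-o(1))q)$. A.a.s.\ this copy is $(\alpha,N,\eta)$-generic and accounts for a $1-o(1)$ fraction of the edges of $L_i$, and all degrees in $L_i$ are $(1+o(1))2nq$. Apply Theorem \ref{poincare} to the three copies, with $o$ the minimizer of its left side, and average. This gives (\ref{local}) with $\theta<1$, and Lemma \ref{garland} finishes the proof.
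\end{proof}

\section{A mixing lemma for CAT(0) cones}\label{s:mixing}

\subsection{Cones}

In a CAT(0) space, the midpoint $q$ of $x$ and $y$ satisfies
\begin{equation}\label{CN}
\rho(w,q)^2\le\tfrac12\rho(w,x)^2+\tfrac12\rho(w,y)^2-\tfrac14\rho(x,y)^2
\end{equation}
for every point $w$.

By a {\bf cone} we mean the Euclidean cone $T$ over a complete CAT(1) space. It is a complete CAT(0) space \cite[Theorem II.3.14]{BH}. Write $0$ for the apex, $tx$ for the dilate of $x$ by $t\ge0$, and
$$|x|=\rho(0,x),\qquad \ip xy=|x||y|\cos\angle(x,y)=\tfrac12\big(|x|^2+|y|^2-\rho(x,y)^2\big).$$
Define $x+y$ to be twice the midpoint of $x$ and $y$. This operation need not be associative, and longer sums are always bracketed from the left. The line $\R$ is a cone, with its usual sum and product.

\begin{lemma}\label{cone}
For all points $w,x,y,a,b$ of a cone,
\begin{enumerate}
\item[(a)] $|x+y|^2=|x|^2+|y|^2+2\ip xy$,
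\item[(b)] $\ip w{x+y}\ge\ip wx+\ip wy$,
\item[(c)] $|\ip wx-\ip wy|\le|w|\,\rho(x,y)$, and
\item[(d)] $\rho(x+y,a+b)^2+\rho(x,y)^2+\rho(a,b)^2\le\rho(x,a)^2+\rho(a,y)^2+\rho(y,b)^2+\rho(b,x)^2$.
\end{enumerate}
\end{lemma}

\begin{proof}
The triangle $0,x,y$ is flat, which gives (a) and equality in (\ref{CN}) for $w=0$. Subtracting this equality from (\ref{CN}) gives (b). If $|w|=1$, then $\ip wx=\lim_{t\to\infty}(t-\rho(tw,x))$, which is $1$-Lipschitz in $x$. This gives (c). For (d), apply (\ref{CN}) with $w$ the midpoint of $a$ and $b$, bound $\rho(w,x)^2$ and $\rho(w,y)^2$ by (\ref{CN}) again, and multiply by $4$.
\end{proof}

For a map $g$ from a finite set $V$ to a cone, put $\|g\|^2=\E_v|g(v)|^2$ with $v$ uniform. For a random point $h$ of a cone, put $\|h\|^2=\E|h|^2$. Call $g$ {\bf centered} if $\E_v\ip w{g(v)}\le0$ for every $w$ in the cone. For $\R$ this means that $g$ has mean zero.

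If $g$ is centered and $v_1,\dots,v_m$ are independent and uniform, then Lemma \ref{cone}(a) and induction on $m$ give
\begin{equation}\label{lln}
\E\,|g(v_1)+\dots+g(v_m)|^2\le m\|g\|^2 .
\end{equation}
This is the counterpart for cones of Sturm's law of large numbers \cite{St}.

\subsection{Random embeddings}

Fix $0<\eta\le\frac12$ and put $m=\lceil\eta^{-2}\rceil$. Call a set $F$ of vertices of a graph $H$ {\bf free} if
$$\delta(S)>|F|-\tfrac1m\qquad\text{whenever }F\subseteq S\subseteq H .$$
Under a random embedding of $H$, the images of the vertices of a free set may be far from independent. The next lemma says that for one-sided estimates we can treat them as if they were independent.

\begin{lemma}\label{mixing}
Let $H$ be a graph in which every single vertex is safe. Let $G$ be $(\alpha,N,\eta)$-generic with $N\ge m|H|$, and let $\phi$ be a uniform embedding of $H$ in $G$. Suppose that $w\notin B$ and that $B\cup\{w\}$ is free. Let $g$ be a centered map from the vertices of $G$ to a cone, and let $h$ be a point of that cone depending only on $\phi|_B$. Then
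$$\E\,\ip{g(\phi(w))}{h}\le5\eta\,\|g\|\,\|h\| .$$
\end{lemma}

\begin{proof}
Since single vertices are safe, $\delta(S)\ge1$ for every nonempty $S\subseteq H$. In particular $\emptyset$ is safe, so embeddings of $H$ exist.

Among the sets containing $B$ on which $\delta$ is smallest, let $\bar B$ be a maximal one. Then $\bar B$ is safe and $\delta(\bar B)\le|B|$. By freeness,
\begin{equation}\label{gain}
\delta(S)-\delta(\bar B)>1-\tfrac1m\qquad\text{whenever }S\supseteq\bar B\cup\{w\}.
\end{equation}
In particular $w\notin\bar B$. Form a graph $H^*$ by gluing $m$ copies $H_1,\dots,H_m$ of $H$ along $\bar B$. Let $w_i\in H_i$ be the copy of $w$, and put $W=\{w_1,\dots,w_m\}$. This set spans no edges. For $S\subseteq H^*$ put $S_0=S\cap\bar B$ and $S_i=S\cap H_i$, so that
\begin{equation}\label{amalgam}
\delta(S)=\delta(S_0)+\sum_{i=1}^m\big(\delta(S_i)-\delta(S_0)\big).
\end{equation}
Since $\bar B$ is safe in $H$, formula (\ref{amalgam}) shows that each $H_i$ is safe in $H^*$.

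We claim that $W$ is safe in $H^*$ as well. Let $S\supsetneq W$. If $S_0=\emptyset$, then $\delta(S_i)\ge1$ for all $i$, with strict inequality for some $i$, and so $\delta(S)>m$. If $S_0\ne\emptyset$, then $\delta(S_0)\ge1$, while submodularity and (\ref{gain}) give
$$\delta(S_i)-\delta(S_0)\ge\delta(S_i\cup\bar B)-\delta(\bar B)>1-\tfrac1m .$$
Again $\delta(S)>m=\delta(W)$, which proves the claim.

Let $\psi$ be a uniform embedding of $H^*$. Let $h^*$ be the value of $h$ at $\psi|_B$, and put $\Sigma=g(\psi(w_1))+\dots+g(\psi(w_m))$. As $G$ has at least $m^2$ vertices, $m$ independent uniform vertices are distinct with probability at least $\frac12$. Since $W$ is safe, the law of $\psi|_W$ therefore has density at most $4$ with respect to the law of $m$ independent uniform vertices. So (\ref{lln}) gives $\|\Sigma\|^2\le4m\|g\|^2$. Since $H_1$ is safe, $\|h^*\|^2\le2\|h\|^2$. By symmetry and Lemma \ref{cone}(b),
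$$\E\,\ip{g(\psi(w_1))}{h^*}\le\frac1m\,\E\,\ip\Sigma{h^*}\le\frac1m\,\|\Sigma\|\,\|h^*\|\le3\eta\,\|g\|\,\|h\| .$$
Finally, the law of $\psi|_{H_1}$ has density within $\eta$ of $1$ with respect to the law of $\phi$. Replacing $\psi|_{H_1}$ by $\phi$ thus changes the left side by at most $\eta\,\E\big(|g(\phi(w))|\,|h|\big)\le2\eta\|g\|\|h\|$.
\end{proof}

\section{Poincar\'e inequalities}\label{s:poincare}

In this section we prove Theorem \ref{poincare}. All constants implied by $O(\cdot)$ are absolute. Let $c_0$ be a sufficiently small absolute constant, and put
$$k=4(d+1),\qquad\eta=c_0k^{-6},\qquad m=\lceil\eta^{-2}\rceil .$$
We have $m\ge4$. Choose the absolute constant $c$ so small that $\epsilon=cd^{-14}$ satisfies
\begin{equation}\label{eps}
18k^2\epsilon<1/m
\end{equation}
for all $d\ge1$, and let $\alpha=\frac12+\epsilon$.

\subsection{Reduction to a cone}

The dimension enters only through a version of Jung's theorem. For a bounded set $P$, let $\rad P$ be the infimum of the radii of balls containing $P$.

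\begin{theorem}[Caprace and Lytchak {\cite[Theorem 1.3]{CL}}]\label{jung}
In a CAT(0) space of dimension at most $d$, every bounded set $P$ satisfies
\begin{equation}\label{jungineq}
(\rad P)^2\le\frac d{2(d+1)}\,(\diam P)^2 .
\end{equation}
\end{theorem}

We pass to the tangent cone at the barycenter, as in \cite{Wa,IN}.

\begin{lemma}\label{tangent}
Let $f$ map a finite set $V$ to a complete CAT(0) space $X$ of dimension at most $d$, and let $o$ minimize $\E_v\rho(o,f(v))^2$. Then there is a centered map $g$ from $V$ to a cone such that $|g(v)|=\rho(o,f(v))$ and $\rho(g(v),g(w))\le\rho(f(v),f(w))$ for all $v,w$, and such that (\ref{jungineq}) holds for every nonempty $P\subseteq g(V)$.
\end{lemma}

\begin{proof}
The completed space of directions at $o$ is CAT(1) \cite[Theorem II.3.19]{BH}. Let $T$ be the cone over it. Let $\log:X\to T$ send $x$ to the point of norm $\rho(o,x)$ in the direction of $x$. This map is $1$-Lipschitz, by the CAT(0) law of cosines. Put $g=\log\circ f$.

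By the first variation formula, the derivative of $\E_v\rho(\cdot,f(v))^2$ along a unit speed geodesic leaving $o$ in direction $w$ is $-2\E_v\ip w{g(v)}$. This is nonnegative, and such directions are dense, so $g$ is centered.

Let $f_t(v)$ be the point a fraction $t$ of the way from $o$ to $f(v)$. Then $\log f_t(v)=tg(v)$, and $\rho(f_t(v),f_t(w))/t\to\rho(g(v),g(w))$ as $t\to0$. So for $U\subseteq V$ we have $\rad g(U)\le t^{-1}\rad f_t(U)$, while $t^{-1}\diam f_t(U)\to\diam g(U)$. Apply Theorem \ref{jung} to $f_t(U)$ and let $t\to0$.
\end{proof}

\subsection{The test graph}

Take $k$ disjoint copies of $K_{2,3}$. We call these the {\bf blocks}, and we call the three vertices on the larger side of a block its {\bf legs}. For each pair of legs in different blocks, add two new vertices, called {\bf connectors}, each adjacent to exactly these two legs. Let $H$ be the resulting graph, and put $N=m|H|$. The graph $H$ is bipartite and has $6k+36\binom k2\le18k^2$ edges. Any two legs are opposite vertices of a $4$-cycle.

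\begin{lemma}\label{test}
Every vertex and every edge is safe in $H$. Every pair of nonadjacent vertices is free, and so is every set of legs with at most two in each block.
\end{lemma}

\begin{proof}
Put $\delta_0(S)=|S|-\frac12e(S)$. By (\ref{eps}),
$$\delta_0(S)-\tfrac1m<\delta(S)\le\delta_0(S).$$
Deleting a vertex with at most two neighbors in $S$ does not increase $\delta_0(S)$. Every nonempty $S$ has such a vertex: a connector if there is one, otherwise a leg if there is one, and otherwise any vertex. Three vertices span at most two edges. It follows that $\delta_0(S)\ge2$ whenever $|S|\ge3$. On a vertex, an edge and a nonadjacent pair, $\delta_0$ takes the values $1$, $\frac32$ and $2$. This proves all but the last assertion.

Let $F$ be a set of legs with at most two in each block, and let $S\supseteq F$. Delete the connectors from $S$. On what remains, $\delta_0$ is a sum over the blocks. By the previous paragraph, a block containing $j\le2$ elements of $F$ contributes at least $j$. Hence $\delta_0(S)\ge|F|$.
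\end{proof}

\subsection{Proof of Theorem \ref{poincare}}

Suppose that the theorem fails for an $(\alpha,N,\eta)$-generic graph $G$ and a map $f$. Apply Lemma \ref{tangent} and rescale. We obtain a centered map $g$ from the vertices of $G$ to a cone, with
$$\|g\|=1\qquad\text{and}\qquad\E_{vw}\,\rho(g(v),g(w))^2<1+\eta ,$$
such that (\ref{jungineq}) holds for subsets of its image.

Let $\phi$ be a uniform embedding of $H$ in $G$. For a vertex $x$ of $H$, we write $x$ also for the random point $g(\phi(x))$. Since vertices and edges are safe,
\begin{equation}\label{marginals}
\big|\,\E|x|^2-1\big|\le\eta\qquad\text{and}\qquad\E\,\rho(x,a)^2\le1+3\eta
\end{equation}
for every vertex $x$ and every edge $xa$ of $H$. In each use of Lemma \ref{mixing} below, the set $B\cup\{w\}$ is free by Lemma \ref{test}.

\begin{lemma}\label{square}
If $x,a,y,b$ is a $4$-cycle of $H$, then
$$\big|\E\ip xy\big|=O(\eta)\qquad\text{and}\qquad\E\,\rho(x+y,a+b)^2=O(\eta).$$
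Consequently, if $x,y,z$ are the legs of a block in any order, then
\begin{equation}\label{tripod}
\E\,\rho(x+y,x+z)^2=O(\eta).
\end{equation}
\end{lemma}

\begin{proof}
Take expectations in Lemma \ref{cone}(d) and use (\ref{marginals}). This gives
$$0\le\E\,\rho(x+y,a+b)^2\le2\,\E\ip xy+2\,\E\ip ab+16\eta .$$
Lemma \ref{mixing} bounds each of $\E\ip xy$ and $\E\ip ab$ above by $O(\eta)$, and both estimates follow. For (\ref{tripod}), compare $x+y$ and $x+z$ with $a+b$, where $a$ and $b$ are the other two vertices of the block.
\end{proof}

So two legs are almost orthogonal on average. The next two lemmas use (\ref{tripod}) to show that they are, with high probability, almost orthonormal.

\begin{lemma}\label{norms}
Put $u(v)=|g(v)|-\E_{v'}|g(v')|$. Then $\|u\|^2=O(\sqrt\eta)$.
\end{lemma}

\begin{proof}
Let $x,y,z$ be the legs of a block. By Lemma \ref{cone}(a),
$$2|x|^2+2|y|^2=|x+y|^2+\rho(x,y)^2=|x+y|^2+\rho(2x,x+y)^2 .$$
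Subtract the same identity with $z$ in place of $y$. The triangle inequality gives
$$\big||y|^2-|z|^2\big|\le\rho(x+y,x+z)\,\big(2|x|+|y|+|z|\big).$$
By (\ref{tripod}) and the Cauchy--Schwarz inequality,
$$\E\,(|y|-|z|)^2\le\E\,\big||y|^2-|z|^2\big|=O(\sqrt\eta).$$
On the other hand, $u$ is a centered map to the cone $\R$. Lemma \ref{mixing} gives $\E\,u(\phi(y))u(\phi(z))\le O(\eta)\|u\|^2$, and hence
$$\E\,(|y|-|z|)^2=\E\,\big(u(\phi(y))-u(\phi(z))\big)^2\ge(2-O(\eta))\,\|u\|^2 .\qedhere$$
\end{proof}

\begin{lemma}\label{orthogonal}
If $w$ and $y$ are legs of different blocks, then $\E\,|\ip wy|=O(\sqrt\eta)$.
\end{lemma}

\begin{proof}
Let $x$ and $z$ be the other legs in the block of $y$, and put
$$\Delta_y=\ip w{x+y}-\ip wx-\ip wy,\qquad\Delta_z=\ip w{x+z}-\ip wx-\ip wz .$$
Both are nonnegative by Lemma \ref{cone}(b). Lemma \ref{mixing}, with $B=\{x,y\}$ and $h=x+y$, gives $\E\ip w{x+y}\le O(\eta)$. Together with Lemma \ref{square} this shows that $\E\Delta_y=O(\eta)$, and likewise $\E\Delta_z=O(\eta)$. By Lemma \ref{cone}(c),
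$$|\ip wy-\ip wz|\le|w|\,\rho(x+y,x+z)+\Delta_y+\Delta_z .$$
So (\ref{tripod}) gives
\begin{equation}\label{swap}
\E\,|\ip wy-\ip wz|=O(\sqrt\eta).
\end{equation}

Now let $h=w$ if $\ip wy>0$, and $h=0$ otherwise. This point depends only on the restriction of $\phi$ to $B=\{w,y\}$, and $B\cup\{z\}$ is free. By (\ref{swap}) and Lemma \ref{mixing},
$$\E\max\{\ip wy,0\}=\E\ip hy\le\E\ip hz+O(\sqrt\eta)\le O(\sqrt\eta).$$
Since $\E\ip wy\ge-O(\eta)$ by Lemma \ref{square}, the negative part of $\ip wy$ also has expectation $O(\sqrt\eta)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{poincare}]
Choose one leg $x_i$ from each block, and let $P=\{x_1,\dots,x_k\}$. This is a random subset of the image of $g$.

We first bound its diameter from above. Since $\E_v|g(v)|\le1$, we have
$$\max_i|x_i|\le1+\Big(\sum_iu(\phi(x_i))^2\Big)^{1/2}.$$
By Lemma \ref{norms}, $\E\max_i|x_i|^2\le1+O(k^{1/2}\eta^{1/4})$. With Lemma \ref{orthogonal} and $\eta=c_0k^{-6}$ this gives
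\begin{equation}\label{diameter}
\begin{aligned}
\E\,(\diam P)^2&\le2\,\E\max_i|x_i|^2+2\sum_{i<j}\E\,|\ip{x_i}{x_j}|\\
&\le2+O\big(k^{1/2}\eta^{1/4}+k^2\eta^{1/2}\big)=2+O\big(c_0^{1/4}/k\big).
\end{aligned}
\end{equation}

Next we bound its radius from below. Put $\Sigma_j=x_1+\dots+x_j$. Then $|\Sigma_j|\le\sum_i|x_i|$, so $\|\Sigma_j\|\le2k$. By Lemma \ref{cone}(a), and Lemma \ref{mixing} with $B=\{x_1,\dots,x_{j-1}\}$,
$$\|\Sigma_j\|^2\le\|\Sigma_{j-1}\|^2+1+\eta+20k\eta\le\|\Sigma_{j-1}\|^2+2 .$$
Hence $\|\Sigma_k\|^2\le2k$. For every point $q$ of the cone, Lemma \ref{cone}(b) gives $\sum_i\ip q{x_i}\le|q||\Sigma_k|$, and so
$$\frac1k\sum_i\rho(q,x_i)^2\ge\frac1k\sum_i|x_i|^2+|q|^2-\frac2k|q||\Sigma_k|\ge\frac1k\sum_i|x_i|^2-\frac{|\Sigma_k|^2}{k^2}.$$
The right side does not depend on $q$, so it is a lower bound for $(\rad P)^2$. Therefore
\begin{equation}\label{radius}
\E\,(\rad P)^2\ge1-\eta-\frac2k .
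\end{equation}

Since $d/(d+1)=1-4/k$, inequalities (\ref{jungineq}), (\ref{diameter}) and (\ref{radius}) combine to give
$$1-\eta-\frac2k\ \le\ 1-\frac4k+O\big(c_0^{1/4}/k\big).$$
This is false when the absolute constant $c_0$ is small enough.
\end{proof}

\section*{Appendix 1: Counting extensions}

We use the following theorem of Kim and Vu \cite{KV}. Let $Z$ be a multilinear polynomial of fixed degree $r\ge1$, with nonnegative coefficients, in $M$ independent Bernoulli variables. Let $E'$ be the largest expectation of a partial derivative of $Z$ of positive order, and let $E=\max\{\E Z,E'\}$. Then there is a constant $a_r$ such that for all $\lambda>1$,
$$\prob\big(|Z-\E Z|>a_r\lambda^r\sqrt{EE'}\big)=O\big(M^{r-1}e^{-\lambda}\big).$$

\begin{proof}[Proof of Lemma \ref{count}]
Fix a graph $H$ on at most $N$ vertices, a safe set $A\subseteq H$, and an injection $A\to[n]$. Let $Z$ count the injections $H\to[n]$ which extend it and which take each of the $r=e(H)-e(A)$ edges not inside $A$ to an edge of $G(n,p)$. If $r=0$, then $Z$ depends only on $n$, $|H|$ and $|A|$. Otherwise $Z$ is a multilinear polynomial of degree $r$ in the edge indicators, and
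$$\E Z=(1+o(1))\nu,\qquad\text{where }\nu=n^{|H|-|A|}p^{r}.$$

Differentiate $Z$ with respect to a nonempty set $I$ of variables. Each injection which contributes sends $|I|$ of the $r$ edges onto $I$. Let $S\supsetneq A$ consist of $A$ and the endpoints of these edges. There are $O(1)$ choices for $S$ and for the injection on $S$, and $|I|\le e(S)-e(A)$. So the expectation of the derivative is at most
$$O(1)\max_{S\supsetneq A}n^{|H|-|S|}p^{e(H)-e(S)}=\nu\max_{S\supsetneq A}n^{\delta(A)-\delta(S)+o(1)}\le\nu n^{-\sigma}$$
for some fixed $\sigma>0$, because $A$ is safe.

Take $\lambda=\log^2n$. We find that $Z=(1+o(1))\nu$, except with probability smaller than any power of $n$. A union bound over the $O(n^N)$ choices of $H$, $A$ and the injection proves the lemma.
\end{proof}

\section*{Appendix 2: From links to fixed points}

\begin{proof}[Proof of Lemma \ref{garland}]
Let $\pi_1(K)$ act on $X$. It acts freely on the vertices of the universal cover $\widetilde K$, so there is an equivariant map $f$ from these vertices to $X$. Choose a triangle of $K$ and an ordering of its corners uniformly at random, and let $(u,v,w)$ be the vertices of a lift. Define
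$$\mathcal E(f)=\E\,\rho(f(u),f(v))^2=\E\,\rho(f(v),f(w))^2 .$$
Given the image of $u$ in $K$, the pair $(v,w)$ corresponds to a uniform oriented edge of its link. So by (\ref{local}) we can choose points $o(u)\in X$, equivariantly, with
$$\E\,\rho(o(u),f(v))^2\le\theta\,\mathcal E(f).$$

Let $f'(u)$ be the midpoint of $f(u)$ and $o(u)$. Convexity of the metric and the triangle inequality give
\begin{align*}
\rho(f'(u),f'(v))&\le\tfrac12\rho(o(u),f(v))+\tfrac12\rho(f(u),o(v)),\\
\rho(f'(u),f(u))&\le\tfrac12\rho(o(u),f(v))+\tfrac12\rho(f(v),f(u)).
\end{align*}
The pairs $(u,v)$ and $(v,u)$ have the same law modulo the group. Hence
$$\mathcal E(f')\le\theta\,\mathcal E(f)\qquad\text{and}\qquad\E\,\rho(f'(u),f(u))^2\le\mathcal E(f).$$

Iterate the map $f\mapsto f'$. The energies decay geometrically, and each vertex of $K$ has positive probability, so the iterates form a Cauchy sequence at every vertex. Their limit is an equivariant map of energy zero. Since $\widetilde K$ is connected and each edge lies in a triangle, this map is constant. Its value is a fixed point.
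\end{proof}

\end{document}
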